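\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thmA*}{Theorem A}
\newtheorem*{thmB*}{Theorem B}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\B{\mathbb B}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\fD{\mathfrak D}
\def\fX{\mathfrak X}
\def\bn{\mathbf n}
\def\ba{\mathbf a}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\SO{{\rm SO}}
\def\Ind{{\rm Ind}}
\def\Eis{{\rm Eis}}
\def\Aut{{\rm Aut}}
\def\<{\langle}
\def\>{\rangle}
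\newcommand{\sg}[1]{{}^\sigma\!#1}

\begin{document}

\title[Abelian surfaces twisted by modular forms]{Deligne's conjecture for abelian surfaces twisted by modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67 (Primary) 11F46, 11F70, 11G18, 11G40 (Secondary)}

\begin{abstract}
Let $A/\Q$ be an abelian surface with ${\rm End}(A_{\bar\Q})=\Z$ and let $f$ be a newform of weight $k\geq 4$, of any level and character. We prove Deligne's conjecture, including Galois equivariance, for all non-central critical values of the degree eight $L$-function $L(s,A\otimes f)$. For even $k$ these are all the critical values. The motive has repeated Hodge numbers, and the Siegel modular forms attached to $A$ are not cohomological. We express the $L$-values as cup products with Eisenstein classes in the coherent cohomology of Shimura varieties for $\SO(2,4)$, and we determine the periods by a comparison with Yoshida lifts.
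\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Critical values of irregular motives}
Deligne's conjecture \cite[Conj.\ 2.8]{Del} predicts each critical value of the $L$-function of a motive, up to a factor in the field of coefficients, as a determinant of periods. Most known cases in higher rank are assembled from {\it regular} motives, whose Hodge numbers are at most one. The automorphic representations attached to these occur in the Betti cohomology of arithmetic groups, which supplies the rational structure.

An abelian surface $A$ has $h^{1,0}=2$. It corresponds to a Siegel modular form of weight two, which does not occur in Betti cohomology and has no transfer to a definite group. In this paper we prove Deligne's conjecture for the tensor product of $h^1(A)$ with the motive of a modular form.

\subsection*{Main results I: Abelian surfaces over $\Q$}
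Let $f$ be a newform of weight $k$ and character $\chi$. We write $\mathcal G(\chi)$ for the Gauss sum and $\<f,f\>={\rm vol}(\Gamma\backslash\mathfrak H)^{-1}\int_{\Gamma\backslash\mathfrak H}|f|^2y^{k-2}dx\,dy$. Let $L(s,A\otimes f)$ be the $L$-function of $h^1(A)\otimes M_f$, without archimedean factor. The Hodge types are $(0,k)$, $(1,k-1)$, $(k-1,1)$, $(k,0)$, each with multiplicity two. So the critical points are the integers $2\leq m\leq k-1$, and the centre is $\frac{k+1}2$.

\begin{thmA*}
Let $A/\Q$ be an abelian surface with ${\rm End}(A_{\bar\Q})=\Z$ and let $f$ be a newform of weight $k\geq4$ and character $\chi$. For all integers $\frac{k+1}{2}<m\leq k-1$ and all $\sigma\in\Aut(\C)$,
$$\sigma\left(\frac{L(m,A\otimes f)}{\pi^{4m}\,\mathcal G(\chi)^2\,\<f,f\>^2}\right)=\frac{L(m,A\otimes \sg f)}{\pi^{4m}\,\mathcal G(\sg\chi)^2\,\<\sg f,\sg f\>^2}.$$
Consequently, Deligne's conjecture holds for $h^1(A)\otimes M_f$ at every non-central critical point. If $k$ is even, it holds at every critical point.
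\end{thmA*}

For example, $L(m,A\otimes\Delta)\in\Q\cdot\pi^{4m}\<\Delta,\Delta\>^2$ for $7\leq m\leq 11$. There is no condition on the reduction of $A$ or on the level of $f$, so Dirichlet twists are included.

{\it Important remark:} We do not assume that $A$ is modular. We use the potential modularity theorem of Boxer--Calegari--Gee--Pilloni \cite{BCGP}, which in turn relies on Arthur's classification for ${\rm GSp}_4$. We prove nothing about the central point for odd $k$, where potential modularity does not even show that the $L$-function is holomorphic.

\subsection*{Main results II: Modular abelian surfaces over totally real fields}
Thm.\ A is deduced from the following result, whose proof does not use Arthur's classification. The word ``modular'' is defined in \S\ref{sect:two}.

\begin{thmB*}
Let $F\neq\Q$ be totally real. Let $A/F$ be a modular abelian surface, $E/F$ a modular elliptic curve and $f$ a Hilbert newform of parallel weight $k\geq4$. Let $\frac{k+1}{2}<m\leq k-1$ and let $S$ be a sufficiently large finite set of places. Then, for all $\sigma\in\Aut(\C)$,
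$$\sigma\left(\frac{L^S(m,A\otimes f)}{L^S(m,E\otimes f)^2}\right)=\frac{L^S(m,A\otimes\sg f)}{L^S(m,E\otimes\sg f)^2}.$$
\end{thmB*}

\subsection*{Comparison with the literature}
For elliptic curves in place of $A$, the result is due to Shimura \cite{Sh1,Sh2}. Critical values for ${\rm GSp}_4\times\GL_2$ have been studied by Furusawa \cite{Fur}, B\"ocherer--Heim \cite{BH}, Morimoto \cite{Mor} and Loeffler--Pilloni--Skinner--Zerbes \cite{LPSZ}, among others, in ranges of weights where the period depends on the Siegel form. Our range, in which $f$ dominates, was treated by Furusawa--Morimoto \cite{FM} for forms on definite orthogonal groups, and by Chen \cite{Che} for sufficiently regular representations of $\GL_n$. These are the results closest to ours. Both need a regular infinitesimal character and so exclude weight two. To our knowledge, Deligne's conjecture for $h^1(A)\otimes M_f$ was not known at any non-central point for any $A$ as in Thm.\ A.

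\subsection*{The method}
We use Furusawa's integral \cite{Fur}, in which an Eisenstein series on $\SO(2,4)$, induced from $f$, is integrated against a Siegel form $\varphi$ over $\SO(2,3)$. When $f$ dominates, the Eisenstein series is not holomorphic. We show that it defines a coherent cohomology class of degree three at each real place. A differential operator (\S\ref{sect:diff}) carries this class to the top degree cohomology of the Siegel variety, where Serre duality pairs it with $\varphi$. Thus $\varphi$ enters only as an element of $H^0$, and its low weight does no harm.

We prove a multiplicity one statement for the Eisenstein class (\S\ref{sect:eis}) and the non-vanishing of the archimedean integral (\S\ref{sect:cup}). The cup product is then the $L$-value times a constant which does not depend on $\varphi$. The constant is eliminated by replacing $\varphi$ with a Yoshida lift (\S\ref{sect:yos}), to which Shimura's theorem applies.

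The reading of period integrals as coherent cup products goes back to Harris and Harris--Kudla \cite{Ha3,HK}, and coherent Eisenstein classes to Harris--Zucker \cite{HZ}. Cancelling unknown constants against an auxiliary representation with the same archimedean components is a technique of Grobner--Lin \cite{GL} and Chen \cite{Che}. The descent to $\Q$ follows Taylor's use of Brauer induction \cite{Tay}.

\section{Preliminaries}

\subsection{Notation}
Until \S\ref{sect:proofA}, $F$ is a totally real field of degree $d\geq2$, with adeles $\A$ and finite adeles $\A^\infty$. The residue field at a finite place $v$ has $q_v$ elements. We put $e(\tau)=e^{2\pi i\tau}$ and let $\psi$ be the character of $F\backslash\A$ which is $e(\cdot)$ at the real places. For $\sigma\in\Aut(\C)$ we define $u_\sigma\in\hat\Z^\times$ by $\sigma(\psi(b))=\psi(u_\sigma b)$, $b\in\A^\infty$. The letter $S$ denotes a finite set of finite places, containing those above $2$ and those where any of our data ramify.

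We fix a Hilbert newform $f$ of parallel weight $k\geq4$, with unitary cuspidal representation $\Sigma$. It is tempered \cite{Bla}. We also fix an integer $\frac{k+1}2<m\leq k-1$ and put
\begin{equation}\label{eq:Nj}
s_0:=m-\tfrac{k+1}2,\qquad N:=m-2,\qquad j:=k-1-m.
\end{equation}
Then $j\geq0$, $N+j=k-3$ and $N-j=2s_0>0$.

\subsection{Orthogonal groups and their domains}\label{sect:groups}
Let $K/F$ be a CM-extension with norm form $\bn$. On $V=Fe_1\oplus Fe_2\oplus K\oplus Fe_2^*\oplus Fe_1^*$ we consider the quadratic form
$$Q(ae_1+te_2+w+\tau e_2^*+be_1^*)=ab+t\tau-\bn(w),$$
with bilinear form $(\cdot,\cdot)$ normalized by $(e_i,e_i^*)=1$. Let $x=e_2^*-e_2$, $G=\SO(V)$ and $H=\SO(x^\perp)$. The space $x^\perp$ is split, so $H\cong{\rm PGSp}_4$ for every $K$.

Let $\check X$ be the quadric of isotropic lines in $V$ and $\check X'\subset\check X$ that of $x^\perp$. We use the affine chart
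$$Z(\tau,w,t)=e_1^*+\tau e_2^*+w+te_2-(t\tau-\bn(w))e_1 .$$
In it, $\check X'$ is the zero locus of $z:=(Z,x)=t-\tau$. At a real place we put
$$y={\rm Im}\,\tau,\qquad \eta={\rm Im}(w)/y,\qquad r={\rm Im}\,t-y\,\bn(\eta).$$
The symmetric spaces of $G$ and $H$ have two components each, namely $\fD=\{y>0,\ r>0\}$, resp.\ $\fD'=\fD\cap\{z=0\}$, and their complex conjugates.

Let $P=MN_P$ be the stabilizer of the plane $\<e_1,e_2\>$. Then $M=\GL_2\times T$, where $T=\SO(\bn)$ has $F$-points $K^\times/F^\times$, and $\delta_P=|\det|^3$. In coordinates, $P$ acts as follows.
\begin{itemize}
\item $N_P$ is generated by the translations of $w$ and $t$ and by the maps
$$(\tau,w,t)\mapsto(\tau,\ w+\tau w_0,\ t+\bn(w,w_0)+\tau\bn(w_0)).$$
\item $\gamma\in\SL_2$, with matrix $\left(\begin{smallmatrix}a&b\\c&d'\end{smallmatrix}\right)$ on $e_2^*,e_1^*$ and $J=c\tau+d'$, sends $Z(\tau,w,t)$ to
$$J\cdot Z\big(\gamma\tau,\ w/J,\ t-c\,\bn(w)/J\big).$$
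\item A scalar $\lambda\in\GL_2$ sends $Z(\tau,w,t)$ to $\lambda^{-1}Z(\tau,\lambda w,\lambda^2t)$.
\end{itemize}
Let $\ba(u)\in H\cap M$ be given by $e_1\mapsto ue_1$, $e_1^*\mapsto u^{-1}e_1^*$. Let $N'\subset H$ be the group of translations $n:(\tau,w,t)\mapsto(\tau+b,w+w_0,t+b)$, and put $\psi(n):=\psi(b)$. Then $R:=TN'$ is a Bessel subgroup of $H$, and $P\cap H=\ba(\GL_1)R$.

\subsection{Coherent cohomology}\label{sect:coh}
For integers $n\geq0$ and $l$, let $\cS_n(l)$ be the following homogeneous bundle on $\check X$. Its sections are the functions $\Psi(Z,\xi)$ on $\{Q(Z)=Q(\xi)=(Z,\xi)=0\}$ which are homogeneous of degree $-l$ in $Z$, are homogeneous polynomials of degree $n$ in $\xi$, and are invariant under $\xi\mapsto\xi+cZ$. If $\cL$ is the tautological line bundle, $\cS_n(l)$ is $\cL^l$ tensored with the harmonic polynomials of degree $n$ on $\cL^\perp/\cL$. In the chart, $dZ$ identifies $\xi$ with an isotropic tangent vector. There is an invariant pairing $\cS_n(l)\otimes\cS_n(l')\to\cS_0(l+l')$ such that
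\begin{equation}\label{eq:repro}
\<\Psi,(\nu,\cdot)^n\>=\Psi(\nu)\qquad\text{for isotropic }\nu .
\end{equation}
The canonical bundles of $\check X$ and $\check X'$ are $\cL^4$ and $\cL^3$. We put
$$\cV:=\cS_N(1-j)\ \text{ on }\check X,\qquad \cW:=\cL\ \text{ on }\check X'.$$

The Shimura varieties of $H\subset G$ have dimensions $3d$ and $4d$ and reflex field $\Q$. The tensor products of $\cV$ and of $\cW$ over the real places are defined over $\Q$ and give automorphic vector bundles. Let $\cH_G$ and $\cH_H$ be the cohomology groups in degree $3d$ of their canonical extensions to toroidal compactifications, in the limit over all levels. Let $\mathbf S_2$ be the space of holomorphic cusp forms of parallel weight two on $H(F)\backslash H(\A)$, i.e., of cuspidal sections of $\cL^2$.

Let $U_\infty\subset G(F\otimes\R)$ be the stabilizer of the point with coordinates $(i,0,i)$ at all real places. Let $\mathfrak p^-$ be the antiholomorphic tangent space and $\cV_0$ the fibre there. For a $(\mathfrak g,U_\infty)$-module $Y$ we write $H^*(Y)$ for the cohomology of the usual complex
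$$C^*(Y)={\rm Hom}_{U_\infty}(\textstyle\bigwedge^*\mathfrak p^-,\,Y\otimes\cV_0).$$
We use the same notation at a single place. If $Y$ consists of functions on the group, then cochains are $\cV$-valued forms of type $(0,*)$ and the differential is $\bar\partial$. We need the following general facts.
\begin{enumerate}
\item[(C1)] Canonical models give $\sigma$-linear actions of $\Aut(\C)$ on $\cH_G$, $\cH_H$ and $\mathbf S_2$, which commute with $G(\A^\infty)$, resp.\ $H(\A^\infty)$. Serre duality gives an $H(\A^\infty)$-invariant, $\Aut(\C)$-equivariant pairing $\<\cdot,\cdot\>:\cH_H\times\mathbf S_2\to\C$. Suppose that a class is represented by a form which has moderate growth together with all its derivatives. Then the pairing is a fixed non-zero multiple of the integral over $H(F)\backslash H(\A)$. See \cite{Ha1,Ha3,Mil}.
\item[(C2)] The natural map $H^{3d}(\cA)\to\cH_G$ is an isomorphism, where $\cA$ is the space of automorphic forms on $G(F)\backslash G(\A)$. See \cite{Su}.
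\item[(C3)] An $H$-equivariant differential operator from $\cV$ on $\check X$ to $\cW$ on $\check X'$, defined over $F$, induces a map $\cH_G\to\cH_H$ which commutes with $H(\A^\infty)$ and $\Aut(\C)$. On representing forms it acts coefficientwise at each real place. Indeed, such an operator is a jet map, followed by restriction and a map of homogeneous bundles. Each of these is defined on canonical models and on canonical extensions, the first one through logarithmic jets. See \cite{Ha1,Ha2}.
\end{enumerate}

\subsection{Siegel forms of weight two}\label{sect:two}
We call $0\neq\varphi\in\mathbf S_2$ an {\it eigenform} if it is a Hecke eigenvector at almost all $v$. Let $\gamma_v\in{\rm Sp}_4(\C)$ be its Satake parameters and $\alpha_v,\beta_v$ those of $\Sigma$. We put
\begin{gather*}
L^S(s,\varphi)=\prod_{v\notin S}\det(1-\gamma_vq_v^{\frac12-s})^{-1},\\
L^S(s,\varphi\otimes f)=\prod_{v\notin S}\det\big(1-\gamma_v\otimes{\rm diag}(\alpha_v,\beta_v)\,q_v^{\frac k2-s}\big)^{-1}.
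\end{gather*}

\begin{defn}
An abelian surface $A/F$ is {\it modular} if $L^S(s,A)=L^S(s,\varphi)$ for an eigenform $\varphi$. An eigenform is {\it admissible} if it arises in this way, or if $L^S(s,\varphi)=L^S(s,g_1)L^S(s,g_2)$ for Hilbert newforms $g_1,g_2$ of parallel weight two and trivial character.
\end{defn}

Admissible forms are permuted by $\Aut(\C)$, which acts on the coefficients of $L^S(s,\varphi)$. If $\varphi$ is admissible, the eigenvalues of $\gamma_v$ have absolute value one. Moreover, $L^S(s,\varphi)$ comes from an $\ell$-adic representation $\varrho_\varphi$ with Hodge--Tate weights in $\{0,1\}$. Likewise, $f$ has a representation $\varrho_f$ with weights $0,k-1$. See \cite{Bla,Ski}.

Let $\Lambda$ be a character of $T(F)\backslash T(\A)$ which is trivial at the real places. For $\varphi\in\mathbf S_2$ put
$$B_\varphi(h)=\int_{R(F)\backslash R(\A)}\varphi(tnh)\Lambda(t)\psi(n)^{-1}\,dt\,dn ,$$
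with total volume one. Then $B_\varphi(h_\infty h^\infty)=B_\infty(h_\infty)\,b^\Lambda_\varphi(h^\infty)$, where, at each real place, $B_\infty$ corresponds to the section which is $e(\tau)$ on $\fD'$ and zero on the other component. The $q$-expansion principle \cite[II]{Ha1} shows that
\begin{equation}\label{eq:qexp}
b^{\sg\Lambda}_{\sg\varphi}(h)=\kappa_\sigma\cdot\sigma\big(b^\Lambda_\varphi(\ba(u_\sigma)^{-1}h)\big),\qquad h\in H(\A^\infty),
\end{equation}
with a constant $\kappa_\sigma\neq0$ which does not depend on $\varphi$ and $h$.

\begin{lem}\label{lem:bessel}
For every $0\neq\varphi\in\mathbf S_2$ there are $K$ and $\Lambda$ such that $b_\varphi^\Lambda\neq0$.
\end{lem}
\begin{proof}
Some Fourier coefficient of $\varphi$ is non-zero as a function on $H(\A^\infty)$. Its index is a totally positive binary form. Let $K$ be the discriminant field of this form. Binary forms with the same discriminant field are similar, so we may move the index to our character of $N'$ by the Siegel Levi subgroup. Now expand along the compact group $T(F)\backslash T(\A^\infty)$.
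\end{proof}

\subsection{Shimura's theorem}
We shall use it in the following form.

\begin{thm}[{\cite[Thm.\ 4.2]{Sh2}, \cite[Thm.\ 3]{Sh1}}]\label{thm:shimura}
Let $g,g'$ be Hilbert newforms of parallel weight two and trivial character. Then, for all $\sigma\in\Aut(\C)$,
$$\sigma\left(\frac{L^S(m,g\otimes f)}{L^S(m,g'\otimes f)}\right)=\frac{L^S(m,\sg g\otimes\sg f)}{L^S(m,\sg g'\otimes\sg f)}.$$
For elliptic newforms, the number $L^S(m,g\otimes f)/\big((2\pi i)^{2m-k}\pi^k\mathcal G(\chi)\<f,f\>\big)$ is equivariant in the same sense.
\end{thm}

These $L$-values are finite and non-zero. This follows from absolute convergence if $m>\frac k2+1$, and from \cite{JS,Sha} if $m=\frac k2+1$.

\section{A differential operator}\label{sect:diff}

We construct an $H$-equivariant differential operator $\cD$ from $\cV$ to $\cW$. It is a differential symmetry breaking operator in the sense of \cite{KP}. For the computation in \S\ref{sect:arch} it is best to define its adjoint, which we assemble from three invariant operations.
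\begin{enumerate}
\item[(a)] The function $z=(Z,x)$ is an $H$-invariant section of $\cS_0(-1)$.
\item[(b)] Extend a function of degree $-1$ homogeneously off the cone and apply the Laplacian of $Q$. As $\dim V=6$, the result on the cone is independent of the extension. This gives a $G$-equivariant operator $\square:\cS_0(1)\to\cS_0(3)$. In the chart, it is $\partial_\tau\partial_t$ plus a second order operator in $w$ with constant coefficients.
\item[(c)] The map $g\mapsto\partial_\xi^Ng:=\frac{d^N}{d\lambda^N}g(Z+\lambda\xi)|_{\lambda=0}$ is a $G$-equivariant operator $\cS_0(1-N)\to\cS_N(1)$. Invariance under $\xi\mapsto\xi+cZ$ holds because the derivatives of order $N-1$ of $g$, on the plane $\<Z,\xi\>$, have degree zero. (This is Bol's identity.) In the chart, $\partial_\xi$ is the ordinary directional derivative.
\end{enumerate}

Let $\phi$ be a local section of $\cL^2$ on $\check X'$. We use the coordinates $(\tau,w,z)$ and write tangent vectors as $\xi=(\xi',\zeta)$, where $\zeta$ is the $z$-component. The divisor $z=0$ is non-characteristic for $\square$. Hence there is a unique formal section $u_\phi$ of $\cS_0(1)$ with $\square u_\phi=0$ and $u_\phi=z\phi+O(z^2)$. It has the form
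$$u_\phi=\sum_{n\geq0}z^{n+1}\,u_n(\partial)\phi,$$
where $u_n(\partial)$ is an operator of order $n$ in $(\tau,w)$ with constant coefficients. We put
$$\cP_\phi:=z^{-j-2}\,\partial_\xi^N(z^Nu_\phi).$$
This is a formal section of $\cS_N(j+3)$ with a pole of order at most $j+1$, and $\phi\mapsto\cP_\phi$ is $H$-equivariant.

For a section $\Psi$ of $\cV$, the pairing $\<\cP_\phi,\Psi\>$ takes values in $\cL^4$, so it is a $4$-form with a pole along $\check X'$. Its coefficient of $z^{-1}dz$ is a $3$-form on $\check X'$, which depends bidifferentially on $(\phi,\Psi)$. Integration by parts defines a differential operator $\cD$ such that
\begin{equation}\label{eq:D}
{\rm Res}_{z=0}\<\cP_\phi,\Psi\>\equiv\phi\cdot\cD\Psi
\end{equation}
modulo exterior derivatives of bidifferential expressions. This property determines $\cD$ uniquely, and a change of coordinates alters the residue only by such an exterior derivative. Therefore $\cD:\cV\to\cW$ is $H$-equivariant. It is defined over $F$, so (C3) gives a map $\cD:\cH_G\to\cH_H$.

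By the binomial theorem, the coefficient of $z^{-1}$ in $\cP_\phi$ is $\mathcal R(\xi)\phi$, where
\begin{equation}\label{eq:R}
\mathcal R(\xi)=\sum_{n=0}^j\binom N{j-n}\frac{(N+n+1)!}{(j+1)!}\ \zeta^{N-j+n}\,\partial_{\xi'}^{\,j-n}\,u_n(\partial).
\end{equation}
If $\Psi$ does not depend on $z$, only this coefficient contributes to \eqref{eq:D}.

\section{Eisenstein classes}\label{sect:eis}

\subsection{Induced representations}\label{sect:ind}
Fix $K$ and $\Lambda$ and let
$$I(s)=\Ind_{P(\A)}^{G(\A)}[\Sigma|\!\det\!|^s\otimes\Lambda]\qquad\text{(normalized induction)}.$$
We abbreviate $I_v=I_v(s_0)$ and $I^\infty=\otimes'_{v\nmid\infty}I_v$. Since $\Sigma$ is tempered and $s_0>0$, every $I_v$ is a standard module. So it has a unique maximal submodule $I_v^0$, the kernel of the standard intertwining operator, and its endomorphisms are scalars. We put $J_v=I_v/I_v^0$.

We realize $\Sigma$ in its Whittaker model for the character which is $\psi(-b)$ on $\tau\mapsto\tau+b$. Evaluating at $1\in M$, we regard the elements of $I(s)$ as complex functions $W$ on $G(\A)$. They satisfy $W(tng)=\Lambda(t)\psi(n)^{-1}W(g)$ for $tn\in R(\A)$. As $s_0+\frac32\in\frac k2+\Z$, the representation $\Sigma|\!\det\!|^{s_0+3/2}$ is cohomological. Hence, as in \cite[\S3]{RS}, the formula
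\begin{equation}\label{eq:sigmaW}
\sg W(g):=\sigma\big(W(\ba(u_\sigma)^{-1}g)\big)
\end{equation}
defines a $\sigma$-linear $G(\A^\infty)$-isomorphism from $I^\infty$ onto the corresponding space for $(\sg f,\sg\Lambda)$.

\subsection{The archimedean cocycle}
Let $v$ be real. On $\fD$ consider the isotropic vector field $\nu=(1,\eta,\bn(\eta))$, in the coordinates $(\tau,w,t)$, and the $\cV$-valued form of type $(0,3)$
$$\Theta:=y^{k-4}\,(\nu,\xi)^N\,d\bar\tau\wedge d^2\bar w .$$
The formulas of \S\ref{sect:groups} show that $\nu$ is invariant under $N_P$ and $T$. They also show that pull-back by $\gamma\in\SL_2(\R)$, resp.\ by a scalar $\lambda>0$, multiplies the section $(\nu,\xi)^N$ of $\cV$ by $J^{N+j-1}=J^{k-4}$, resp.\ by $\lambda^{N-j+1}$. So $\Theta$ is invariant under $N_P$ and $T$, and
\begin{equation}\label{eq:theta}
\gamma^*\Theta=\bar J^{-k}\,\Theta,\qquad\lambda^*\Theta=\lambda^{2s_0+3}\,\Theta .
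\end{equation}
The function $r$ is invariant under $N_P$, $T$ and $\SL_2(\R)$, and $\lambda^*r=\lambda^2r$.

\begin{lem}\label{lem:cocycle}
For all $s$ we have $C^i(I_v(s))=0$ for $i<3$, and $\dim C^3(I_v(s))=1$. The space $C^3(I_v)$ is spanned by the form $\omega_v$ which equals $\overline{e(\tau)}\,\Theta$ on $\fD$ and vanishes on the other component. It is a cocycle with values in $I_v^0$.
\end{lem}
\begin{proof}
The group $P(F_v)$ is transitive on the symmetric space, and the stabilizer of $(i,0,i)$ is $\SO(2)\times T(F_v)$. By Frobenius reciprocity, $C^i(I_v(s))$ is the space of invariants of this group in $\Sigma_v\otimes\bigwedge^i(\mathfrak p^-)^*\otimes\cV_0$.

We count the weights of $\SO(2)$ as powers of $J$. On $\cL^\perp/\cL$ they are $1,0,0,-1$. So on $\cV_0$ they lie between $j-1-N$ and $j-1+N=k-4$, and the largest one occurs only on $(\nu,\xi)^N$. On $d\bar\tau$, the two components of $d\bar w$, and $d\bar t$ they are $2,1,1,0$. Hence the weights of $\bigwedge^*(\mathfrak p^-)^*\otimes\cV_0$ lie in $(-k,k]$, and $k$ occurs only on $\Theta$ and $\Theta\wedge d\bar t$. The weights of $\Sigma_v$ are $\pm k,\pm(k+2),\dots$, each with multiplicity one. This proves the first assertion.

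By \eqref{eq:theta}, the generator of $C^3(I_v(s))$ is $r^{s-s_0}\Theta$ times the antiholomorphic Whittaker function of weight $k$. So it is $r^{s-s_0}\omega_v$. The form $\omega_v$ is closed, because it is independent of $t$ and has top degree in $\bar\tau,\bar w$. On the other hand, $\bar\partial r\wedge\omega_v\neq0$, so $C^3(I_v(-s_0))$ contains no non-zero cocycle. Thus the intertwining operator $I_v\to I_v(-s_0)$ kills $\omega_v$.
\end{proof}

\subsection{The Eisenstein map}
For $\Phi\in I(s_0)$ let $\Phi_s$ be the flat section through $\Phi$ and $\cE(\Phi,s)$ its Eisenstein series. It has at most a simple pole at $s_0$. The residue is an equivariant map from $I(s_0)$ to the semisimple module $\cA^2$ of square-integrable automorphic forms \cite[IV.3.11]{MW}. So it kills every pure tensor which has a component in some $I_v^0$.

In particular, $\cE(\Phi):=\cE(\Phi,s_0)$ is defined on $\otimes_{v|\infty}I_v^0\otimes I^\infty$. It is equivariant there. Indeed, let $X$ be an element of the Lie algebra or of the group at one place, and let $\Phi$ be a pure tensor. Then $X\Phi_s-(X\Phi)_s=(s-s_0)\Phi'(s)$ for a holomorphic section $\Phi'(s)$, and $X\cE(\Phi)-\cE(X\Phi)$ is the residue attached to $\Phi'(s_0)$. This tensor differs from $\Phi$ at one place only. As $d\geq2$, it still has a component in some $I_v^0$, so the residue vanishes.

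With $\omega=\otimes_{v|\infty}\omega_v$, we obtain a $G(\A^\infty)$-equivariant map
$$\Eis:I^\infty\to H^{3d}(\cA)=\cH_G,\qquad W\mapsto[\cE(\omega\otimes W)].$$

\subsection{A multiplicity one theorem}

\begin{lem}\label{lem:mult}
Let $\theta:I^\infty\to\cH_G$ be $G(\A^\infty)$-equivariant. There is $c\in\C$ such that $\theta-c\cdot\Eis$ takes values in the image of $H^{3d}(\cA^2)$.
\end{lem}
\begin{proof}
{\it Step 1:} The space $\cA$ is the direct sum of its subspaces $\cA_{\fX'}$ of given cuspidal support $\fX'$ \cite[III.3.2]{MW}. Let $\fX$ be the class of $(M,\Sigma|\!\det\!|^{s_0}\otimes\Lambda)$. Suppose that $\theta$ has a non-zero component at a datum $\fX'$ on a proper Levi subgroup. We claim that $\fX'=\fX$.

The two data have the same Satake parameters almost everywhere. In the standard representation of the dual group, those of $\fX$ belong to
$$\Sigma|\!\det\!|^{s_0}\boxplus\Sigma^\vee|\!\det\!|^{-s_0}\boxplus{\rm AI}(\Lambda),$$
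where ${\rm AI}$ is automorphic induction from $K$. So four of the six eigenvalues have absolute value $q_v^{\pm s_0}$, with $s_0\geq\frac12$.

Suppose that $\fX'$ lives on $\GL_1\times\SO_4$. This $\SO_4$ is isogenous to ${\rm Res}_{K/F}\SL_2$. By the bound $7/64$ towards the Ramanujan conjecture for $\GL_2/K$ \cite{BB}, at least four eigenvalues have absolute value strictly between $q_v^{-1/2}$ and $q_v^{1/2}$. This is a contradiction.

By \cite[Thm.\ 4.4]{JS}, $\fX'$ does not live on the minimal Levi subgroup either, and it is the class of $(M,\Sigma|\!\det\!|^{s_0}\otimes\Lambda^{\pm1})$. At a place split in $K$, the Satake parameters of these two data are
\begin{equation}\label{eq:satake}
(\alpha_vq_v^{-s_0},\ \beta_vq_v^{-s_0},\ \lambda_v^{\pm1}),
\end{equation}
where $\lambda_v$ is the parameter of $\Lambda$. They are conjugate under the Weyl group of type $D_3$ only if $\lambda_v^2=1$. If this holds at almost all split places, then $\Lambda^2=1$. The claim follows.

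{\it Step 2:} Put $\rho=\Sigma|\!\det\!|^{s_0}\otimes\Lambda$ and $\tilde I=\Ind[\rho\otimes\C[Y]]$, where $Y=\log|\!\det\!|$. The constant term along $P$ of a form in $\cA_\fX$ has exponents $\pm s_0$. The part with exponent $s_0$ defines an equivariant map ${\rm ct}:\cA_\fX\to\tilde I$. Its kernel lies in $\cA^2$ by Langlands's criterion \cite[I.4.11]{MW}.

The weight count in Lem.\ \ref{lem:cocycle} shows that $C^i(\tilde I)=0$ for $i<3d$, and that $C^{3d}(\tilde I)$ is isomorphic to $\tilde I^\infty:=\Ind_{P(\A^\infty)}^{G(\A^\infty)}[\rho^\infty\otimes\C[Y]]$. Hence $H^{3d}$ of any submodule of $\tilde I$ embeds in $\tilde I^\infty$, and we get an exact sequence
$$H^{3d}(\ker{\rm ct})\longrightarrow H^{3d}(\cA_\fX)\stackrel{\rm ct}{\longrightarrow}\tilde I^\infty .$$
By the formula for the constant term of an Eisenstein series, ${\rm ct}\circ\Eis$ is the inclusion $I^\infty\subset\tilde I^\infty$. It remains to see that every equivariant map $I^\infty\to\tilde I^\infty$ is a multiple of this inclusion.

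{\it Step 3:} Take an unramified split place $v$ and $n\in\{1,2\}$ with $\alpha_v^n+\beta_v^n\neq0$. An element of the Bernstein centre acts on $I_v(s)$ by
$$b(s)=(\alpha_v^n+\beta_v^n)q_v^{-ns}+(\alpha_v^{-n}+\beta_v^{-n})q_v^{ns}+\lambda_v^n+\lambda_v^{-n},$$
and on $\tilde I^\infty$ by $b(s_0+\partial_Y)$. The first two terms have different absolute values at $s_0$, so $b'(s_0)\neq0$. The $b(s_0)$-eigenspace in $\tilde I^\infty$ is therefore $I^\infty$. Finally, the endomorphisms of $I^\infty$ are scalars.
\end{proof}

\begin{prop}\label{prop:mult}
Let $\theta:I^\infty\to\cH_G$ be $G(\A^\infty)$-equivariant. There is $c\in\C$ such that
$$\<\cD\,\theta(W),\varphi\>=c\,\<\cD\,\Eis(W),\varphi\>$$
for all $W\in I^\infty$ and all admissible eigenforms $\varphi$.
\end{prop}
\begin{proof}
Take $c$ from Lem.\ \ref{lem:mult} and put $\epsilon=\theta-c\cdot\Eis$. Its image is a direct sum of irreducible unitary representations. So for every finite $v$, the map $\epsilon$ factors through $J_v$ in the $v$-th variable, and it vanishes unless $J_v$ is unitary.

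Let $v$ be split in $K$ and unramified for all data, including $\varphi$. We drop it from the notation for Satake parameters. Then $J_v$ is spherical, with parameter $(\alpha q^{-s_0},\beta q^{-s_0},\lambda)$. Under the isogeny with $\SL_4$, its exponents are $(s_0,0,0,-s_0)$. By Tadi\'c's classification \cite{Tad}, it can be unitary only in the following two cases:
\begin{enumerate}
\item[(i)] $s_0=1$, and one of $\alpha\lambda^{\pm1},\beta\lambda^{\pm1}$ equals $1$;
\item[(ii)] $s_0=\frac12$ and $\alpha\beta=1$.
\end{enumerate}
This settles the case $s_0>1$.

For the other cases, observe that if a Hodge--Tate representation of ${\rm Gal}(\bar K/K)$ has no weight $0$, then a positive density of Frobenius elements do not have the eigenvalue $1$. Otherwise every element of the image would have this eigenvalue, by Chebotarev's theorem. The Lie algebra of the image would then consist of singular matrices, and so would its scalar extension, which contains the Sen operator \cite{Sen}.

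If $s_0=1$, then $k$ is odd. We apply the observation to $\varrho_f(\frac{k-1}2)\otimes(\Lambda\oplus\Lambda^{-1})$ and find a split $v$ at which (i) fails. So $\epsilon=0$.

If $s_0=\frac12$, then $k$ is even. We apply it to $\varrho_f\otimes\varrho_\varphi(\frac k2)$, whose weights $\pm\frac k2,\pm(\frac k2-1)$ are non-zero. We find a split $v$ at which $\alpha^{\pm1}$ is not an eigenvalue of $\gamma_v$. We may assume that (ii) holds at $v$. Let $\Pi_v$ be the spherical representation of $H(F_v)$ generated by $\varphi$. It suffices to show that $J_v\otimes\Pi_v$ has no non-zero $H(F_v)$-invariant functional.

The parameter of $J_v$ is conjugate to $(\alpha q^{-1/2},\alpha q^{1/2},\lambda^{-1})$. So $J_v$ is a direct summand of the unitary representation $\Ind_P^G[(\alpha\circ\det)\otimes\lambda^{-1}]$, where we view $\alpha$ and $\lambda$ as unramified characters. By Witt's theorem, $H$ has two orbits on isotropic planes, according to whether or not the plane lies in $x^\perp$. The stabilizers are a parabolic subgroup with Levi factor $\GL_2$, and $\ba(\GL_1)TN'$. Each contains the unipotent radical of a maximal parabolic subgroup of $H$, on which the inducing character is trivial. By Frobenius reciprocity, an invariant functional would force a character $\alpha^{\pm1}|\cdot|^b$, with $b\in\R$, to occur in the cuspidal support of $\Pi_v$. The eigenvalues of $\gamma_v$ have absolute value one, so $b=0$. This contradicts the choice of $v$.
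\end{proof}

\section{The cup product}\label{sect:cup}

\subsection{The archimedean factor}\label{sect:arch}
At a real place, $e(\tau)\,\cD\omega_v\wedge d\tau\wedge d^2w$ is an $N'(\R)$-invariant form of top degree on $\fD'$. We put
$$Z_\infty(s):=\int_{N'(\R)\backslash\fD'}r^{s-s_0}\,e(\tau)\,\cD\omega_v\wedge d\tau\wedge d^2w .$$

\begin{prop}\label{prop:arch}
The integral converges absolutely for ${\rm Re}\,s>s_0-1$, and $Z_\infty(s_0)\neq0$.
\end{prop}
\begin{proof}
The domain of integration is the cone $\mathcal C=\{y>0,\ \bn(\eta)<1\}$, with Lebesgue measure in $(y,{\rm Im}\,w)$. In the coordinates $(\tau,w,z)$ we have $\nu=(\nu',\zeta)$, where $\nu'=(1,\eta)$ and $\zeta=\bn(\eta)-1$. On $\fD'$ we have $r=-y\zeta$.

The coefficient of $\omega_v$ is $g\cdot(\nu,\xi)^N$, with $g=\overline{e(\tau)}y^{k-4}$, and it does not depend on $z$. By \eqref{eq:repro} and \eqref{eq:D}, the coefficient of $\cD\omega_v$ is $\mathcal R(\nu)^\dagger g$, where $\dagger$ denotes the formal adjoint. Since $k-4-j=N-1\geq0$, the function $e(\tau)\mathcal R(\nu)^\dagger g$ is $e^{-4\pi y}$ times a polynomial in $y$ and $\eta$. This gives the convergence.

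Next we integrate by parts. On functions of the imaginary parts, the vector field $\delta=\partial_\tau+\eta\cdot\partial_w$ is a multiple of the radial derivative. So it kills $\eta$ and $\zeta$, and it is tangent to the boundary of $\mathcal C$. Hence the $n$-th term of \eqref{eq:R} at $\xi=\nu$ is a multiple of $\zeta^{N-j+n}\delta^{j-n}u_n(\partial)$, and its adjoint sends $g$ to
$$u_n(\partial)^\dagger\big(\zeta^{N-j+n}(\delta^\dagger)^{j-n}g\big).$$
The operator $u_n(\partial)$ has order $n$, while the function in brackets vanishes to order greater than $n$ on the boundary $\zeta=0$. So neither $u_n(\partial)$ nor $\delta$ produces boundary terms there. All functions involved are bounded near the vertex and decay at infinity. Thus, up to a non-zero constant,
$$Z_\infty(s_0)=\int_{\mathcal C}g\cdot\mathcal R(\nu)e(\tau).$$

For $\phi=e(\tau)$ we have $u_\phi=(e(t)-e(\tau))/2\pi i$, so $u_n(\partial)\phi=(2\pi i)^n\phi/(n+1)!$. Moreover $\delta\phi=2\pi i\,\phi$. The integrand is therefore
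$$(2\pi i)^j\,e^{-4\pi y}y^{k-4}\sum_{n=0}^j\binom N{j-n}\frac{(N+n+1)!}{(j+1)!\,(n+1)!}\,\zeta^{N-j+n}.$$
On each disc $y={\rm const}$, the function $\zeta$ is uniformly distributed in $[-1,0]$. So the mean of $\zeta^a$ is $(-1)^a/(a+1)$. Writing $p=n+1$, the mean of the sum is
$$\frac{(-1)^{N-j+1}N!}{(j+1)!^2}\sum_{p=1}^{j+1}(-1)^p\binom{j+1}p\frac{(N+p)!}{(N-j+p)!}.$$
Now $(N+p)!/(N-j+p)!$ is a polynomial of degree $j$ in $p$. Hence the same sum, taken from $p=0$, vanishes. The mean is thus
$$\frac{(-1)^{N-j}\,N!^2}{(j+1)!^2\,(N-j)!}\neq0,$$
and the remaining integral $\int_0^\infty e^{-4\pi y}y^{k-2}dy$ is positive.
\end{proof}

\subsection{Furusawa's integral}
We call $W\in I^\infty$ a {\it test vector} if $W=W_S\otimes W^S$, where $W^S$ is spherical with $W^S(1)=1$, and $W_S$ has compact support modulo $R(F_S)$ on $H(F_S)$. We then put
$$Z_S(W,\varphi):=\int_{R(F_S)\backslash H(F_S)}W_S(h)\,b^\Lambda_\varphi(h)\,dh,$$
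for an invariant measure which gives rational volume to compact open sets. This is a finite sum. The conjugate $\sg W$ is a test vector for $(\sg f,\sg\Lambda)$. Left translation by $\ba(u_\sigma)$ preserves the measure, so \eqref{eq:qexp} and \eqref{eq:sigmaW} give
\begin{equation}\label{eq:ZS}
Z_S(\sg W,\sg\varphi)=\kappa_\sigma\cdot\sigma(Z_S(W,\varphi)).
\end{equation}

\begin{lem}\label{lem:test}
If $b^\Lambda_\varphi\neq0$ and $b^\Lambda_{\varphi'}\neq0$, then for large $S$ there is a test vector $W$ with $Z_S(W,\varphi)Z_S(W,\varphi')\neq0$.
\end{lem}
\begin{proof}
Choose $S$ such that both functions are non-zero on $H(F_S)$. The orbit $PH$ is open in $G$. The image of $P\cap H$ in $\GL_2$ is the mirabolic subgroup, and the Kirillov model of $\Sigma_v$ contains $C_c^\infty(F_v^\times)$. So every smooth function on $H(F_S)$, which transforms by $\Lambda\psi^{-1}$ under $R(F_S)$ and has compact support modulo this group, is the restriction of some $W_S$. Both linear forms are therefore non-zero, and we take $W_S$ outside their kernels.
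\end{proof}

\begin{prop}\label{prop:cup}
There is a constant $C=C(f,\Lambda,m,S)\neq0$ such that
$$\<\cD\,\Eis(W),\varphi\>=C\cdot Z_S(W,\varphi)\cdot L^S(m,\varphi\otimes f)$$
for all test vectors $W$ and all admissible eigenforms $\varphi$ which are unramified outside $S$ and satisfy $Z_S(W,\varphi)\neq0$. In particular, $L^S(s,\varphi\otimes f)$ is holomorphic at $s=m$.
\end{prop}
\begin{proof}
The operator $\cD$ acts on cochains through the enveloping algebra. So the top degree cochain $\cD\omega$ is given by a single vector $\Phi_\infty\in\otimes_{v|\infty}I_v^0$. Put $\Phi=\Phi_\infty\otimes W$. By (C1), (C3) and the equivariance of $\cE$, the left hand side is a fixed non-zero multiple of the value at $s_0$ of
$$\mathcal Z(s)=\int_{H(F)\backslash H(\A)}\cE(\Phi,s)(h)\,\varphi(h)\,dh .$$
This is Furusawa's integral \cite{Fur}, written for $\SO(V)$ instead of ${\rm GU}(2,2)$. See \cite[Ch.\ 2]{PSS} for number fields, and \cite{GPR,JZ} for the orthogonal formulation.

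Of the two $H$-orbits on isotropic planes, the closed one contributes zero because $\varphi$ is cuspidal. On the open one we insert the Whittaker expansion of $\Sigma$, which is a sum over $\ba(F^\times)$. For ${\rm Re}\,s\gg0$ this gives
$$\mathcal Z(s)=\int_{R(\A)\backslash H(\A)}\Phi_s(h)B_\varphi(h)\,dh .$$
For $v\notin S$, a spherical Bessel function is determined by its Hecke eigenvalues and its value at $1$ \cite{Sug}. So the places outside $S$ split off. By the unramified computation in the references above, they contribute
$$\frac{L^S(s+\frac{k+1}2,\varphi\otimes f)}{L^S(s+1,\Sigma\times{\rm AI}(\Lambda))\ L^S(2s+1,\omega_\Sigma)},$$
where $\omega_\Sigma$ is the central character. The denominator is independent of $\varphi$, and it is an absolutely convergent Euler product at $s_0$. The places in $S$ contribute an entire function, with value $Z_S(W,\varphi)$ at $s_0$. Each real place contributes a fixed non-zero multiple of $Z_\infty(s)$. We conclude by Prop.\ \ref{prop:arch}.
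\end{proof}

\section{Auxiliary Yoshida lifts}\label{sect:yos}

\begin{prop}\label{prop:yos}
For all $K$ and $\Lambda$ there is an eigenform $\varphi'\in\mathbf S_2$ such that $b^\Lambda_{\varphi'}\neq0$ and $L^S(s,\varphi')=L^S(s,g_1)L^S(s,g_2)$, with Hilbert newforms $g_1,g_2$ of parallel weight two and trivial character.
\end{prop}
\begin{proof}
{\it Step 1:} Let $\B$ be a totally definite quaternion algebra over $F$ which contains $K$, and let $G'=\B^\times/F^\times$, viewed as an algebraic group containing $T$. The space of locally constant functions on $G'(F)\backslash G'(\A^\infty)$ is a multiplicity free sum of irreducible representations. Let $\mu$ be the functional given by integration against $\Lambda$ over $T(F)\backslash T(\A^\infty)$. We claim that $\mu$ is non-zero on infinitely many summands.

Suppose not. Choose a place $v$, inert in $K$, at which all data are unramified and $T(F_v)\subset{\rm PGL}_2(\mathcal O_v)$. Some non-zero spherical Hecke operator $h_v$ kills the finitely many summands in question, so $\mu\circ h_v=0$. But $T(F)\backslash\big(T(\A^{\infty,v})\times G'(F_v)\big)$ injects into $G'(F)\backslash G'(\A^\infty)$, and $\mu\circ h_v$ is the image of the non-zero, compactly supported measure $\Lambda(t)h_v(g)\,dt\,dg$. This proves the claim.

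At most two of these summands are one-dimensional. So there are distinct infinite-dimensional summands $\Sigma_1,\Sigma_2$ with non-zero $\Lambda$-period. Conjugating by the normalizer of $T$, we see that their $\Lambda^{-1}$-periods are non-zero too. Let $g_1,g_2$ be their Jacquet--Langlands transfers.

{\it Step 2:} We take theta lifts of $\phi_1\otimes\phi_2\in\Sigma_1\otimes\Sigma_2$ from ${\rm GSO}(\B)$ to ${\rm GSp}_4$, with the Gaussian at the real places and a Schwartz function $\vartheta$ on $(\B\otimes\A^\infty)^2$. They are holomorphic of weight two, have trivial central character, and are cuspidal because $\Sigma_1\neq\Sigma_2$. Their $L$-function is $L^S(s,g_1)L^S(s,g_2)$. See \cite{Yos,Rob}.

Let $x_0\in\B^2$ be a basis of $K$. The pairs with the same Gram matrix form a single closed $\SO(\B)$-orbit, with stabilizer $\SO(K^\perp)$. Unfolding as in \cite{PT}, the value $b^\Lambda(1)$ of the lift is a non-zero multiple of
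$$\int_{\SO(K^\perp)(\A^\infty)\backslash\SO(\B)(\A^\infty)}\vartheta(h^{-1}x_0)\,p(h)\,dh .$$
Here $p(h)$ is the product of the toric periods, against $\Lambda^{\pm1}$, of the two factors of $h\cdot(\phi_1\otimes\phi_2)$. By Step 1 we may assume that $p(1)\neq0$. The function $p$ is locally constant. So the integral is non-zero if $\vartheta$ is the characteristic function of a small neighbourhood of $x_0$.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Thm.\ B}
Let $\varphi$ be an eigenform attached to $A$. Choose $(K,\Lambda)$ by Lem.\ \ref{lem:bessel}, then $\varphi'$ by Prop.\ \ref{prop:yos}, and then $S$ and $W$ by Lem.\ \ref{lem:test}.

Let $\sigma\in\Aut(\C)$ and let $\Eis^\sigma$ be the Eisenstein map for $(\sg f,\sg\Lambda)$. By (C1) and \S\ref{sect:ind}, the rule $\theta(\sg W'):=\sigma(\Eis(W'))$ defines a linear $G(\A^\infty)$-equivariant map on the induced representation for $(\sg f,\sg\Lambda)$. We apply Prop.\ \ref{prop:mult} to it. Together with (C1) and (C3), it gives a single constant $c$ such that, for both $\phi=\varphi$ and $\phi=\varphi'$,
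$$\sigma\big(\<\cD\,\Eis(W),\phi\>\big)=\<\cD\,\theta(\sg W),\sg\phi\>=c\,\<\cD\,\Eis^\sigma(\sg W),\sg\phi\>.$$
We insert Prop.\ \ref{prop:cup} on both sides, and cancel the non-zero factor $\sigma(Z_S(W,\phi))$ by means of \eqref{eq:ZS}. This yields
$$\sigma\big(L^S(m,\phi\otimes f)\big)=c'\cdot L^S(m,\sg\phi\otimes\sg f),$$
with the same constant $c'$ for $\varphi$ and $\varphi'$. For $\varphi'$ the $L$-values are non-zero, so we may divide. The Euler factors of $A$ have rational coefficients, so $\sg\varphi$ is again attached to $A$. We obtain
$$\sigma\left(\frac{L^S(m,A\otimes f)}{L^S(m,g_1\otimes f)\,L^S(m,g_2\otimes f)}\right)=\frac{L^S(m,A\otimes\sg f)}{L^S(m,\sg g_1\otimes\sg f)\,L^S(m,\sg g_2\otimes\sg f)}.$$
By Thm.\ \ref{thm:shimura}, each $g_i$ may be replaced by the newform of $E$. \qed

\subsection{Proof of Thm.\ A}\label{sect:proofA}
Now $A$ and $f$ are defined over $\Q$. We use potential modularity in the following form.

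\begin{thm}[{\cite[\S\S2.9, 8.3, 9.2, 9.3]{BCGP}}]\label{thm:bcgp}
Let $A/\Q$ be an abelian surface with ${\rm End}(A_{\bar\Q})=\Z$. There is a finite, totally real Galois extension $F'/\Q$ with the following property. Over every subfield $F$ with $F'/F$ solvable, $A$ is modular, and $H^1(A)$ corresponds to a cuspidal automorphic representation of $\GL_4/F$ of symplectic type.
\end{thm}

By Solomon's induction theorem, there are such subfields $F_i$ and integers $n_i$ with
\begin{equation}\label{eq:brauer}
\mathbf 1=\sum_in_i\,\Ind_{F_i}^\Q\mathbf 1 .
\end{equation}
We may assume that no $F_i$ equals $\Q$. Indeed, if $\Q$ occurs, then the conclusion of Thm.\ \ref{thm:bcgp} holds over all totally real abelian fields, by cyclic base change for $\GL_4$ and the transfer in \cite[\S2.9]{BCGP}. For the group $(\Z/p)^2$ one has
$$p\cdot\mathbf 1=\sum_{|\Gamma|=p}\Ind_\Gamma\mathbf 1-\Ind_{\{1\}}\mathbf 1 .$$
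Subtracting this relation for $p=2$ from the one for $p=3$, we express $\mathbf 1$ through totally real abelian fields different from $\Q$.

Fix an elliptic curve $E/\Q$ with complex multiplication. It is modular over every $F_i$. The form $f$ has a base change to every $F_i$. This is classical if $f$ has complex multiplication, and is proved in \cite{Die} and \cite[Thm.\ 1.1]{CNT} otherwise. Let $S$ be a large finite set of primes. By \eqref{eq:brauer},
$$\frac{L^S(m,A\otimes f)}{L^S(m,E\otimes f)^2}=\prod_i\left(\frac{L^S(m,A_{F_i}\otimes f_{F_i})}{L^S(m,E_{F_i}\otimes f_{F_i})^2}\right)^{n_i}.$$
All factors are finite and non-zero, by absolute convergence or, at $m=\frac k2+1$, by \cite{JS,Sha} applied to $\GL_4\times\GL_2$. Each factor is $\Aut(\C)$-equivariant by Thm.\ B, hence so is the left hand side.

The Weil--Deligne representations of $A$, $E$ and $f$ are independent of $\ell$ and compatible with $\Aut(\C)$. So the Euler factors at $S$ are equivariant. Their poles lie in ${\rm Re}\,s\leq\frac k2$. Therefore
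\begin{equation}\label{eq:final}
\sigma\left(\frac{L(m,A\otimes f)}{L(m,E\otimes f)^2}\right)=\frac{L(m,A\otimes\sg f)}{L(m,E\otimes\sg f)^2}.
\end{equation}
The formula of Thm.\ A now follows from the second part of Thm.\ \ref{thm:shimura}.

It remains to compare with Deligne's periods. Let $A'/\Q$ be any abelian variety. Since $k\geq3$, the step of the Hodge filtration which defines $c^\pm(h^1(A')\otimes M_f)$ is $H^1_{dR}(A')\otimes{\rm Fil}^{k-1}M_f$. Hence
$$c^\pm(h^1(A')\otimes M_f)=\delta(h^1(A'))\,\big(c^+(M_f)c^-(M_f)\big)^{\dim A'},$$
and $\delta(h^1(A'))\in(2\pi i)^{-\dim A'}\Q^\times$. So the period of each critical twist of $h^1(A)\otimes M_f$ is the square of the period for $h^1(E)\otimes M_f$. For the latter motive, Deligne's conjecture is Shimura's theorem \cite{Sh1}. Thus \eqref{eq:final} is Deligne's conjecture for $h^1(A)\otimes M_f$ at the critical points $m>\frac{k+1}2$.

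Finally, Thm.\ \ref{thm:bcgp} and \eqref{eq:brauer} give the functional equation which relates $L(s,A\otimes f)$ to $L(k+1-s,A\otimes\bar f)$. The determinant of our motive is a Tate twist of a Dirichlet motive, so the conjecture is compatible with this functional equation \cite[Th\'eor\`eme 5.6]{Del}. This gives the critical points $m<\frac{k+1}2$. \qed

\end{document}
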